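\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,framed,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\vc}{\mathrm{vc}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\T}{^{\top}}

\title{On the Round Complexity of Approximate Matching\\ in the Broadcast Congested Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the number of rounds needed to find an approximately maximum matching in the \emph{broadcast congested clique}. In this model each vertex knows its own neighbors, and in each round it writes one short message on a shared blackboard. For messages of polylogarithmic length, the known bounds were $\Omega(\log\log n)$ and $O(\log n/\log\log n)$ rounds.

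We show that $O(\log\log n)$ rounds suffice for a $(1+\eps)$-approximate matching and a $(2+\eps)$-approximate vertex cover, for any constant $\eps>0$, even when \emph{every} message has $O(\log n)$ bits. More generally, $O(1+\log(\log n/\log b))$ rounds suffice with $b$-bit messages, for all $\log n\le b\le n$. For matching, this meets the lower bound of Assadi, Kol, and Zhang (FOCS 2022) at every such $b$. It also implies that matching markets in which both sides communicate need exponentially fewer rounds than those in which only one side does.

Our protocols use \emph{vertex sampling} for estimation, as do Assadi, Khanna, and Li (SODA 2017). In our model the sampled vertices cannot afford to report the subgraph that they induce. We prove that this subgraph can still be estimated in spectral norm in one round: the other vertices report random walks of length three between sampled vertices, and the estimate is a matrix cube root.
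\end{abstract}

\section{Introduction}\label{sec:intro}

The \emph{broadcast congested clique}~\cite{DKO14}, also known as the shared blackboard model or as adaptive distributed sketching, is a basic model for studying interaction in graph problems. There is one player for each vertex of an $n$-vertex graph, and this player knows the neighbors of its vertex. In each round, all players simultaneously write a message on a public blackboard. The \emph{bandwidth} of a protocol is the length of the longest message. Every edge is seen by two players, which makes the model strong. For instance, a spanning forest can be found in one round with polylogarithmic bandwidth~\cite{AGM12}.

Matching has a special place in this model, because it describes a market with unit-demand participants. The number of rounds then measures how much interaction an efficient allocation requires. This number is essentially known when only one side of the market speaks. When both sides speak, the upper and lower bounds have been exponentially far apart. This paper closes that gap. We review the earlier work first and then state our results.

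\subsection{Models and Previous Work}

\paragraph{One-sided markets.} Here the graph is bipartite and only the vertices on one side send messages. Dobzinski, Nisan, and Oren~\cite{DNO14} introduced this problem and gave a constant-factor approximation in $O(\log n)$ rounds. For polylogarithmic bandwidth, Alon, Nisan, Raz, and Weinstein~\cite{ANRW15} proved a lower bound of $\Omega(\log\log n)$ rounds. Braverman and Oshman~\cite{BO17} raised it to a nearly tight $\Omega(\log n/\log\log n)$.

\paragraph{Two-sided markets and general graphs.} When all vertices speak, a maximal matching can be found in $O(\log n)$ rounds~\cite{II86}. With polylogarithmic bandwidth, edge sampling in the style of~\cite{LMSV11} improves this to $O(\log n/\log\log n)$. We know of no earlier protocol with polylogarithmic bandwidth and $(\log n)^{1-\Omega(1)}$ rounds, for any constant approximation ratio. On the lower bound side, Assadi, Kol, and Oshman~\cite{AKO20} showed that maximal matching needs polynomial bandwidth in one round. Assadi, Kol, and Zhang~\cite{AKZ22} then proved that an $r$-round constant-factor approximation needs bandwidth $\Omega(n^{1/20^{r+1}})$. At polylogarithmic bandwidth this gives $\Omega(\log\log n)$ rounds, the two-sided counterpart of~\cite{ANRW15}. Whether the stronger bound of~\cite{BO17} also has a two-sided counterpart remained open.

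\paragraph{Related models.} In the LOCAL model, approximating matching within a constant factor takes $\Omega(\sqrt{\log n/\log\log n})$ rounds~\cite{KMW16}; see~\cite{DP26} for a recent account. In massively parallel computation, the \emph{round compression} technique of Czumaj et al.~\cite{CLM18} led to $O(\log\log n)$ rounds~\cite{GGK18,ABB19}. In dynamic streams, $O(\log\log n)$ passes suffice~\cite{ABK25}. These fast algorithms gather the edges of sampled subgraphs of polynomial degree. An edge is known only to its endpoints, so running them on a blackboard makes some players write $n^{\Omega(1)}$ bits. The same distinction between average and worst-case message length is raised as an open question in~\cite{AKZ22} for maximal independent sets.

We are thus led to the following question: \emph{If every player is limited to short messages, how many rounds does approximate matching take? Does it help substantially that both endpoints of an edge can speak?}

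\subsection{Our Results}

Let $\opt(G)$ and $\vc(G)$ be the sizes of a maximum matching and of a minimum vertex cover of $G$. For $\log n\le b\le n$, define
\[
R=R(n,b):=1+\log\frac{\log n}{\log b}.
\]
Thus $R=\Theta(\log\log n)$ when $b$ is polylogarithmic, and $R=O(1)$ when $b=n^{\Omega(1)}$.

\begin{theorem}\label{thm:main}
For every constant $\eps\in(0,1/2)$ and every $\log n\le b\le n$, there are randomized protocols of bandwidth $O(b)$ that output:
\begin{enumerate}
\item a vertex cover $C$ with $\E|C|\le(2+\eps)\vc(G)$, in $O(R/\eps)$ rounds;
\item a matching $M$ with $\E|M|\ge(1-\eps)\opt(G)$, in $O(\eps^{-2}\log(1/\eps)\cdot R)$ rounds, if $G$ is bipartite and the two sides are known;
\item a matching $M$ with $\E|M|\ge(1-\eps)\opt(G)$, in $2^{O(1/\eps)}\cdot R$ rounds, for every graph $G$.
\end{enumerate}
The outputs are always feasible, and the bounds on rounds and bandwidth hold in every execution.
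\end{theorem}

The guarantees hold with high probability at the cost of a factor $O(\log n)$ in bandwidth. One runs independent copies in parallel with a smaller $\eps$, keeps the best output, and applies Markov's inequality to $|C|$ and to $\opt(G)-|M|$. Together with the lower bound of~\cite{AKZ22}, Theorem~\ref{thm:main} answers the question above.

\begin{corollary}\label{cor:tight}
For every constant $\alpha>1$ and every $\log n\le b\le n$, the round complexity of $\alpha$-approximate matching with bandwidth $b$ is $\Theta(R(n,b))$. In particular, it is $\Theta(\log\log n)$ for logarithmic and polylogarithmic bandwidth.
\end{corollary}

In view of~\cite{BO17}, letting both sides of a market speak therefore reduces the number of rounds exponentially.

\paragraph{Estimating a vertex sample.} Assadi, Khanna, and Li~\cite{AKL17} showed that estimating the size of a matching in a stream is cheaper than finding one. Their algorithm lets a random induced subgraph stand in for the whole graph, and asks this subgraph only for an estimate. Our protocol is similar in this respect. We need much more than one number from the sample, and our main technical result provides it.

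\begin{theorem}\label{thm:sample}
Let $G$ have maximum degree at most $\Delta$, where $(\ln n)^{360}\le\Delta\le n$. Let $W$ be a public set that contains each vertex independently with probability $p=\Delta^{-1/6}$. There is a one-round protocol in which each player writes at most three vertex names, after which, with probability at least $1-n^{-10}$, the blackboard determines the adjacency matrix of $G[W]$ up to an error of $\Delta^{-1/40}\cdot p\Delta$ in spectral norm.
\end{theorem}

Degrees in $G[W]$ are at most about $p\Delta$, so the relative error is polynomially small. Sampling polylogarithmically many edges of $G[W]$ per vertex gives only an inverse polylogarithmic error.

We have not optimized any constants. Our results concern approximate matchings, and they do not determine the round complexity of \emph{maximal} matching.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} The vertex set is $V=[n]$, and $n$ is sufficiently large throughout. We write $N(v)$ for the neighborhood of $v$ and $e_v$ for the $v$-th standard basis vector. The symbol $\norm{\cdot}$ denotes the Euclidean norm of a vector and the spectral norm of a matrix. For a graph with adjacency matrix $A$ and a real upper bound $\Delta$ on its degrees, we put $P:=A/\Delta$. This matrix is symmetric, its row sums are at most $1$, and
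\[
\norm{P}\le1,\qquad \norm{Pe_v}^2\le1/\Delta .
\]
A set is \emph{$p$-random} if it contains each vertex independently with probability $p$. The \emph{selector} of a set is the diagonal $0/1$ matrix that indicates it.

\subsection{The Communication Model}

We use the model of~\cite{AKZ22}. The players have public and private randomness, local computation is unrestricted, and the output is determined by the blackboard and the public randomness. We call anything determined by these two \emph{public}. A protocol can be run on any subgraph of $G$ in which each vertex knows its incident edges. An $\alpha$-approximate matching protocol outputs disjoint vertex pairs, of which at least $\opt(G)/\alpha$ are edges in expectation.

\begin{fact}[{\cite[Result 2]{AKZ22}}]\label{fact:akz}
Any $r$-round protocol that approximates maximum matching within a constant factor on $n$-vertex bipartite graphs has bandwidth $\Omega(n^{1/20^{r+1}})$.
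\end{fact}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
Fact~\ref{fact:akz} gives $20^{r+1}=\Omega(\log n/\log b)$. As $r\ge1$, we get $r=\Omega(R)$. The upper bound is Theorem~\ref{thm:main}, with each message of $O(b)$ bits spread over $O(1)$ rounds.
\end{proof}

\subsection{Tools from Matrix Analysis}

We use the Chernoff bound in the following form. If $X$ is a sum of independent $0/1$ variables and $\E X\le m$, then $\Pr(X\ge2m)\le e^{-m/3}$. We also use the matrix Bernstein inequality.

\begin{fact}[{\cite[Theorem 1.6]{Tro12}}]\label{fact:bern}
Let $Z_i$ be finitely many independent $n\times n$ random matrices with $\E Z_i=0$ and $\norm{Z_i}\le\rho$. Suppose $\norm{\sum_i\E Z_iZ_i\T}\le m$ and $\norm{\sum_i\E Z_i\T Z_i}\le m$. Then for all $t\ge0$,
\[
\Pr\Big(\Big\lVert\sum_iZ_i\Big\rVert\ge t\Big)\le2n\exp\Big(-\frac{t^2/2}{m+\rho t/3}\Big).
\]
\end{fact}

\begin{lemma}\label{lem:rankone}
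Let $(g_i,h_i)$ be independent pairs of random vectors in $\RR^n$, all of norm at most $1$. Suppose $\norm{\sum_i\E g_ig_i\T}\le m$ and $\norm{\sum_i\E h_ih_i\T}\le m$, where $m\ge\ln n$. Then with probability at least $1-n^{-11}$,
\[
\Big\lVert\sum_i\big(g_ih_i\T-\E g_ih_i\T\big)\Big\rVert\le20\sqrt{m\ln n}.
\]
\end{lemma}
\begin{proof}
Put $Z_i:=g_ih_i\T-\E g_ih_i\T$. Then $\norm{Z_i}\le2$ and $\E Z_iZ_i\T\preceq\E\norm{h_i}^2g_ig_i\T\preceq\E g_ig_i\T$. Likewise $\E Z_i\T Z_i\preceq\E h_ih_i\T$. Apply Fact~\ref{fact:bern} with $t=20\sqrt{m\ln n}\le20m$. The failure probability is at most $2n\exp(-\frac{600}{43}\ln n)\le n^{-11}$.
\end{proof}

Every real symmetric matrix has a real symmetric cube root, obtained by taking the real cube root of each eigenvalue. This operation is stable. Up to its constant, the next lemma is a case of a theorem of Aleksandrov and Peller~\cite{AP10}. We include a direct proof.

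\begin{lemma}\label{lem:cube}
For real symmetric matrices $X$ and $Y$, we have $\norm{X-Y}^3\le4\norm{X^3-Y^3}$.
\end{lemma}
\begin{proof}
Let $Z:=X-Y$, and take a unit vector $\xi$ with $Z\xi=\delta\xi$ and $|\delta|=\norm{Z}$. Put $a:=\norm{X\xi}$ and $c:=\norm{Y\xi}$, so that $a+c\ge|\delta|$. Since $X^3-Y^3=X^2Z+XZY+ZY^2$,
\[
\big|\xi\T(X^3-Y^3)\xi\big|=\big|\delta a^2+(X\xi)\T Z(Y\xi)+\delta c^2\big|\ge|\delta|(a^2-ac+c^2)\ge|\delta|\frac{(a+c)^2}{4}\ge\frac{|\delta|^3}{4}.\qedhere
\]
\end{proof}

\section{Technical Overview}\label{sec:tech}

We start from the standard primal-dual process for matching and vertex cover. All edges begin with weight $1/n$ and grow geometrically. A vertex \emph{freezes}, and its edges stop growing, once their total weight reaches $1$. This takes $\Theta(\log n)$ steps. Round compression~\cite{CLM18,GGK18} performs $\Omega(\log\Delta)$ steps at once on a vertex sample, where $\Delta$ bounds the degrees among unfrozen vertices. This reduces $\Delta$ to $\Delta^{1-\Omega(1)}$. The sample must have degree $\Delta^{\Omega(1)}$, however, so its vertices cannot write down their edges.

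\paragraph{Learning the sample from outside.} Let $W$ be the sample. The vertices outside $W$ have much more bandwidth in total, but they see no edge of $G[W]$. They do see walks $u-v-w-u'$ with $u,u'\in W$: the player $v$ can name $u$ and $w$, and the player $w$ can name $u'$. This yields about $1/p$ random walks for each sampled vertex, enough to estimate the $W\times W$ block of $A^3$.

The cube of the adjacency matrix of $G[W]$ counts those same walks whose two middle vertices also fall in $W$. As $W$ is random, this cube is close to $p^2$ times the block that we have estimated. Taking a cube root recovers $G[W]$ in spectral norm. Walks of length two would not do, as squaring loses the signs of the eigenvalues. In a bipartite graph $v$ and $w$ lie on opposite sides, so this step uses both sides of the market.

Sampling walks to approximate a matrix power appears in~\cite{CCL15}, and the spectral behavior of random submatrices is studied in~\cite{RV07}. To our knowledge, the step back from the power to the unreported submatrix is new.

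\paragraph{Running many steps on estimates.} Errors in spectral norm could be amplified at every step of the process. We avoid this by never comparing our execution with an ideal one. For each step we draw a fresh sample, as is common in sparsified simulations (e.g.,~\cite{GU19}). The estimated matrices are used to \emph{predict} publicly what the sampled vertices do in that step. Every vertex then acts on the predictions for its sampled neighbors. A sampled vertex and its predictor start from the same earlier predictions, so they differ by only one application of the estimation error. The total error is small relative to the number of vertices that freeze, which matters when $\opt(G)$ is much smaller than $n$.

\paragraph{From constant to $1+\eps$.} The compressed process gives a vertex cover and a matching whose sizes are within a constant factor in expectation. We improve the matching using the auction algorithm of~\cite{ALT21} and the random bipartitions of~\cite{LPP15}. These steps are known in substance. We prove the versions that we need.

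\section{A Spectral Estimate of a Vertex Sample}\label{sec:sample}

We prove Theorem~\ref{thm:sample} with an extra parameter $\lambda\ge1$, which will allow $\lambda$ instances of the protocol to share one round. Throughout this section, $W$ is $p$-random with selector $S$, and
\begin{equation}\label{eq:p}
\Delta^{-1/6}\le p\le\frac{1}{100\ln n}.
\end{equation}
In particular $p\Delta\ge p^{-5}\ge100\ln n$. The matrix to be estimated is $B:=SPS/p$, the adjacency matrix of $G[W]$ divided by $p\Delta$.

\begin{framed}
\noindent\textbf{Protocol $\mathsf{Estimate}(W,p,\lambda)$.}
\begin{enumerate}
\item Each player $v$ makes three independent choices and writes them down.
\begin{itemize}
\item A pointer $\pi(v)$, equal to each neighbor with probability $1/\Delta$, and to $\bot$ otherwise.
\item A vector $g_v$, equal to $e_u$ with probability $1/(2\lambda p\Delta)$ for each $u\in N(v)\cap W$, and to $0$ otherwise. If $|N(v)\cap W|>2p\Delta$, then $g_v:=0$.
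\item A vector $h_v$ with the same distribution as $g_v$.
\end{itemize}
\item With $h_\bot:=0$, let $Y:=4\lambda^2p\sum_vg_vh_{\pi(v)}\T$. Output the symmetric cube root $H$ of $(Y+Y\T)/2$.
\end{enumerate}
\end{framed}

\begin{lemma}\label{lem:estimate}
With probability at least $1-n^{-10}$, we have $\norm{H-B}\le10\lambda^{2/3}(p\ln n)^{1/6}$.
\end{lemma}

Theorem~\ref{thm:sample} is the case $\lambda=1$ and $p=\Delta^{-1/6}$, where the bound is at most $\Delta^{-1/40}$. We prove the lemma by showing that both $B^3$ and $Y$ are close to $SP^3S/p$.

\begin{claim}\label{clm:middle}
With probability at least $1-n^{-11}$, both $\norm{PS}^2\le2p$ and $\norm{B^3-SP^3S/p}\le40\sqrt{p\ln n}$.
\end{claim}
\begin{proof}
Apply Lemma~\ref{lem:rankone} with one pair for each $u\in V$, both vectors of the pair being $\sqrt\Delta\,PSe_u$. Their outer products sum to $\Delta PSP$, which has expectation $p\Delta P^2$. So we may take $m=p\Delta$. Writing $D:=S/p$, we get
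\[
\norm{PDP-P^2}\le\delta:=20\sqrt{\ln n/(p\Delta)}\le1
\]
with the stated probability. Then $\norm{PS}^2=p\norm{PDP}\le2p$. Moreover, $B^3=S(PDPDP)S/p$ and
\[
PDPDP-P^3=(PDP-P^2)DP+P(PDP-P^2).
\]
As $\norm{D}\le1/p$, it follows that $\norm{B^3-SP^3S/p}\le2\delta/p^2=40\sqrt{\ln n/(p^5\Delta)}$. This is at most $40\sqrt{p\ln n}$ by~\eqref{eq:p}.
\end{proof}

\begin{claim}\label{clm:walks}
With probability at least $1-4n^{-11}$, we have $\norm{Y-SP^3S/p}\le160\lambda^2\sqrt{p\ln n}$.
\end{claim}
\begin{proof}
By the Chernoff bound, with probability at least $1-n^{-11}$ no vertex has more than $2p\Delta$ neighbors in $W$. Fix such a set $W$. Then
\begin{equation}\label{eq:g}
\bar g_v:=\E g_v=\frac{SPe_v}{2\lambda p},\qquad\Big\lVert\sum_v\E g_vg_v\T\Big\rVert\le\frac1{2p}.
\end{equation}
The second bound holds because the matrix is diagonal with entries at most $\Delta/(2\lambda p\Delta)$. The vectors $h_v$ satisfy the same relations. Put $r_w:=\sum_vP_{vw}\bar g_v$, and note that $\norm{r_w}\le1$. We expose the players' choices in two stages.

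First expose the vectors $h_w$. For a unit vector $\xi$, the Cauchy--Schwarz inequality and~\eqref{eq:g} give
\[
\sum_w\langle r_w,\xi\rangle^2\le\sum_w\sum_vP_{vw}\E\langle g_v,\xi\rangle^2\le\frac1{2p}.
\]
So Lemma~\ref{lem:rankone} applies to the pairs $(r_w,h_w)$ with $m=1/p$. The expectation of $\sum_wr_wh_w\T$ is $\sum_{v,w}P_{vw}\bar g_v\bar g_w\T=SP^3S/(2\lambda p)^2$. Hence, except with probability $n^{-11}$,
\begin{equation}\label{eq:stage1}
\Big\lVert\sum_wr_wh_w\T-\frac{SP^3S}{4\lambda^2p^2}\Big\rVert\le20\sqrt{\frac{\ln n}{p}}.
\end{equation}
The matrix $\sum_wh_wh_w\T$ is diagonal, and each entry is a sum of independent $0/1$ variables with total mean at most $1/(2p)$. By the Chernoff bound, its norm is at most $1/p$ except with probability $ne^{-1/(6p)}\le n^{-11}$. Fix vectors $h_w$ that satisfy both bounds.

Now expose $g_v$ and $\pi(v)$. The pairs $(g_v,h_{\pi(v)})$ are independent, and
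\[
\sum_v\E h_{\pi(v)}h_{\pi(v)}\T=\sum_{v,w}P_{vw}h_wh_w\T\preceq\sum_wh_wh_w\T,\qquad
\sum_v\E g_vh_{\pi(v)}\T=\sum_wr_wh_w\T.
\]
Lemma~\ref{lem:rankone} applies again with $m=1/p$. Except with probability $n^{-11}$,
\begin{equation}\label{eq:stage2}
\Big\lVert\sum_vg_vh_{\pi(v)}\T-\sum_wr_wh_w\T\Big\rVert\le20\sqrt{\frac{\ln n}{p}}.
\end{equation}
Add~\eqref{eq:stage1} and~\eqref{eq:stage2}, and multiply by $4\lambda^2p$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:estimate}]
By the two claims, $\norm{Y-B^3}\le200\lambda^2\sqrt{p\ln n}$ with probability at least $1-5n^{-11}$. Since $B^3$ is symmetric, the same bound holds for $\norm{H^3-B^3}$. Lemma~\ref{lem:cube} gives $\norm{H-B}^3\le800\lambda^2\sqrt{p\ln n}$.
\end{proof}

\section{Compressing Many Steps into One Round}\label{sec:compress}

Consider an iteration in which each vertex chooses a number $x_t(v)\in[0,1]$ at step $t$, based on the neighborhood sums $(Px_1)(v),\dots,(Px_{t-1})(v)$. Run directly, it takes one round per step. We show that a single round provides good substitutes $z_t(v)$ for all these sums.

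\begin{theorem}\label{thm:compress}
Let $G$ have maximum degree at most $\Delta$, where $(\ln n)^{360}\le\Delta\le n$. Put $\theta:=\Delta^{1/360}$ and let $k\le\theta$. For $t\in[k]$ and $v\in V$, let $f_{t,v}:\RR^{t-1}\to[0,1]$ be public functions with $|f_{t,v}(a)-f_{t,v}(a')|\le\theta\norm{a-a'}_1$. There is a one-round protocol of bandwidth $O(\log n)$ after which each player $v$ knows numbers $z_1(v),\dots,z_k(v)$ such that the vectors defined by
\[
x_t(v):=f_{t,v}\big(z_1(v),\dots,z_{t-1}(v)\big)
\]
satisfy
\[
\E\sum_{t=1}^k\norm{z_t-Px_t}^2\le\theta^{-10}\,\E\sum_{t=1}^k\norm{x_t}^2+n^{-7}.
\]
\end{theorem}

\begin{framed}
\noindent\textbf{Protocol $\mathsf{Compress}$.} Let $q:=\Delta^{-1/6}=\theta^{-60}$.
\begin{enumerate}
\item Publicly draw independent $q$-random sets $U_1,\dots,U_k$, with selectors $S_1,\dots,S_k$. Put $W_t:=U_1\cup\dots\cup U_t$ and $p_t:=1-(1-q)^t$.
\item For all $t\in[k]$, run $\mathsf{Estimate}(W_t,p_t,k)$ and call its output $H_t$. For $j<t$, put $K_{t,j}:=(p_t/q)\,S_tH_tS_j$.
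\item For $t=1,\dots,k$, compute the public vector $s_t$ that vanishes outside $U_t$ and has
\[
s_t(u):=f_{t,u}\big((K_{t,1}s_1)(u),\dots,(K_{t,t-1}s_{t-1})(u)\big)\qquad\text{for }u\in U_t.
\]
\item Each player $v$ computes $z_t(v):=(Ps_t)(v)/q$ from its own neighborhood.
\end{enumerate}
\end{framed}

Only Step~2 involves communication, and its $k$ instances share one message as follows. The player $v$ uses the same pointer $\pi(v)$ in all instances. To choose $g_v$, it picks a uniform index $t\in[k]$. It then names each vertex of $N(v)\cap W_t$ with probability $1/(2p_t\Delta)$, or names nobody if this set is larger than $2p_t\Delta$. This is its choice in instance $t$, and it uses $g_v=0$ in the other instances. It chooses $h_v$ independently in the same way. Each instance by itself has exactly the distribution of $\mathsf{Estimate}(W_t,p_t,k)$, and the message has $O(\log n)$ bits.

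\begin{claim}\label{clm:fresh}
For every $t$, we have $\E\norm{S_tx_t}^2=q\E\norm{x_t}^2$ and $\E\norm{P(S_t/q-I)x_t}^2\le\E\norm{x_t}^2/(q\Delta)$.
\end{claim}
\begin{proof}
The matrix $H_j$, and by induction the vectors $s_j$ and $z_j$, are functions of $U_1,\dots,U_j$ and the private coins. So $x_t$ is independent of $U_t$, which gives the first statement. Given $x_t$, the vector $P(S_t/q-I)x_t$ is a sum over $u\in V$ of independent mean-zero vectors. The $u$-th of them has expected squared norm at most $x_t(u)^2\norm{Pe_u}^2/q$. This gives the second statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compress}]
We have $q\le p_t\le kq$ and $\ln n\le\theta$, so $q$ and all $p_t$ satisfy~\eqref{eq:p}. Let $\mathcal G$ be the event that the bound of Lemma~\ref{lem:estimate} holds for every $H_t$, and that $\norm{PS_t}^2\le2q$ for every $t$. By that lemma and Claim~\ref{clm:middle}, $\Pr(\mathcal G)\ge1-n^{-9}$. We always have $\sum_t\norm{z_t-Px_t}^2\le kn/q^2\le n^2$. So the complement of $\mathcal G$ contributes at most $n^{-7}$ to the expectation.

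Suppose that $\mathcal G$ holds. For $j<t$, both $U_j$ and $U_t$ lie in $W_t$, and therefore
\[
\norm{K_{t,j}-S_tPS_j/q}\le k\cdot10k^{2/3}(kq\ln n)^{1/6}\le\eta:=10\theta^{-8}.
\]
Let $d_t:=s_t-S_tx_t$ be the prediction error, which is supported on $U_t$. For $u\in U_t$, the numbers $s_t(u)$ and $x_t(u)$ are values of the same function $f_{t,u}$. Their $j$-th arguments are $(K_{t,j}s_j)(u)$ and $z_j(u)=(S_tPS_js_j)(u)/q$, respectively. Hence
\[
\norm{d_t}\le\theta\eta\sum_{j<t}\norm{s_j}.
\]
Put $\gamma:=k\theta\eta\le10\theta^{-6}\le1/2$. By the Cauchy--Schwarz inequality,
\[
\sum_t\norm{d_t}^2\le\gamma^2\sum_t\norm{s_t}^2\le2\gamma^2\sum_t\norm{d_t}^2+2\gamma^2\sum_t\norm{S_tx_t}^2,
\]
so $\sum_t\norm{d_t}^2\le4\gamma^2\sum_t\norm{S_tx_t}^2$. Now write
\[
z_t-Px_t=PS_td_t/q+P(S_t/q-I)x_t.
\]
The first term has squared norm at most $2\norm{d_t}^2/q$. Thus, on $\mathcal G$,
\[
\sum_t\norm{z_t-Px_t}^2\le\frac{16\gamma^2}{q}\sum_t\norm{S_tx_t}^2+2\sum_t\norm{P(S_t/q-I)x_t}^2.
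\]
The right side is nonnegative, so the contribution of $\mathcal G$ is at most its unconditional expectation. By Claim~\ref{clm:fresh}, this is at most $\big(16\gamma^2+2/(q\Delta)\big)\E\sum_t\norm{x_t}^2$. The coefficient is at most $1600\theta^{-12}+2\theta^{-300}\le\theta^{-10}$.
\end{proof}

\section{Upper Bounds for Vertex Cover and $O(1)$-Approximate Matching}\label{sec:constant}

This section proves Part~(1) of Theorem~\ref{thm:main} together with the following lemma.

\begin{lemma}\label{lem:primitive}
There is an $O(R)$-round protocol of bandwidth $O(b)$ that outputs a matching $M$ and a vertex cover $C$ with $\E|C|\le7\E|M|$.
\end{lemma}

\subsection{The Freezing Process}

Fix a constant $\eps\le1/49$. For $t\ge0$, let $\omega_t:=(1+\eps)^t/n$, and let $T$ be the first index with $\omega_T\ge1$. The process has steps $0,\dots,T$. Each vertex $v$ is \emph{active} until it \emph{freezes} at some step $\tau_v$, and we put $\tau_v=\infty$ if it never does. Define
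\[
y_t(v):=\sum_{u\in N(v)}\omega_{\min(t,\tau_u)}.
\]
This quantity depends only on the freezes before step $t$, and $y_t(v)\le y_{t+1}(v)\le(1+\eps)y_t(v)$. The \emph{load} of $v$ is $\ell(v):=y_{\min(\tau_v,T)}(v)$.

In an \emph{exact step} $t$, each active vertex with $y_t(v)\ge1$ freezes and announces this with one bit. Afterwards, the graph induced by the active vertices has maximum degree less than $1/\omega_t$. If steps $t-1$ and $t$ are both exact, then every vertex that freezes at step $t$ has load in $[1,1+\eps]$.

\subsection{A Compressed Phase}

Suppose that an exact step $t_0$ has just been made and that $\Delta:=1/\omega_{t_0}\ge(\ln n)^{360}$. Let $G_0$ consist of the edges between active vertices. Let $P$ be its adjacency matrix divided by $\Delta$, and let $\deg_0$ denote its degrees. Put
\[
\theta:=\Delta^{1/360},\qquad k:=\lfloor\log_{1+\eps}\theta\rfloor\le\theta,\qquad c_j:=\eps(1+\eps)^j.
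\]
Then $c_j\le\eps\theta$ for $j\le k$, and $\omega_{t_0+j+1}-\omega_{t_0+j}=c_j/\Delta$. Let $\chi_j$ be the indicator vector of $\{u:t_0<\tau_u\le t_0+j\}$, so that $\chi_0=0$. For every vertex $v$ that is active after step $t_0$,
\begin{equation}\label{eq:load}
y_{t_0+i}(v)=y_{t_0}(v)+\sum_{j=0}^{i-1}c_j\Big(\frac{\deg_0(v)}{\Delta}-(P\chi_j)(v)\Big).
\end{equation}
The phase evaluates this formula with $z_j$ in place of $P\chi_j$. As in~\cite{CLM18,GGK18}, the freezing threshold is randomized. Let $\psi(y):=\min\{1,\max\{0,(y-1)/\eps\}\}$.

\begin{framed}
\noindent\textbf{Protocol $\mathsf{Phase}$.}
\begin{enumerate}
\item Each active $v$ writes $\deg_0(v)$ and $\bar y(v)$, which is $y_{t_0}(v)$ rounded up to a multiple of $\eps$.
\item Run $\mathsf{Compress}$ on $G_0$. For frozen $v$, use $f_{i,v}:=0$. For active $v$, put $z_0(v):=0$ and use the functions given by
\[
\hat y_i(v):=\bar y(v)+\sum_{j=0}^{i-1}c_j\Big(\frac{\deg_0(v)}{\Delta}-z_j(v)\Big),\qquad x_i(v):=\psi\Big(\max_{1\le i'\le i}\hat y_{i'}(v)\Big).
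\]
\item Each active $v$ draws a uniform $\rho_v\in(0,1]$. If $x_i(v)\ge\rho_v$ for some $i\in[k]$, it takes the first such $i$ and announces $\tau_v:=t_0+i$.
\item Make step $t_0+k+1$ as an exact step.
\end{enumerate}
\end{framed}

The function $\psi$ is $(1/\eps)$-Lipschitz and $c_j\le\eps\theta$, so Theorem~\ref{thm:compress} applies. A phase takes four rounds of bandwidth $O(\log n)$, and it replaces $\Delta$ by $\Delta/(1+\eps)^{k+1}\le\Delta^{359/360}$.

\begin{claim}\label{clm:phase}
Let $F$ be the set of vertices that freeze during the phase, including its last step. Conditioned on the history before the phase,
\[
\E\sum_{v\in F}|\ell(v)-1|\le6\eps\E|F|+\eps n^{-6}.
\]
\end{claim}
\begin{proof}
Let $\err(v):=\sum_{j=1}^kc_j|z_j(v)-(P\chi_j)(v)|$. By~\eqref{eq:load}, for every initially active $v$ and every $i\in[k]$,
\[
|\hat y_i(v)-y_{t_0+i}(v)|\le\eps+\err(v).
\]
Consider $v\in F$ with $\tau_v=t_0+i$. We bound its load from both sides.

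If $i=k+1$, then $\ell(v)\ge1$. Otherwise $x_i(v)>0$, so $\hat y_{i'}(v)>1$ for some $i'\le i$. Since $y_t(v)$ is nondecreasing in $t$, we get $\ell(v)\ge1-\eps-\err(v)$.

If $i=1$, then $y_{t_0+i-1}(v)<1$. Otherwise $x_{i-1}(v)<\rho_v\le1$, so $\hat y_{i-1}(v)<1+\eps$. In both cases $\ell(v)\le(1+\eps)(1+2\eps+\err(v))$. Altogether,
\begin{equation}\label{eq:dev}
|\ell(v)-1|\le4\eps+2\,\err(v)\le5\eps+\err(v)^2/\eps.
\end{equation}

It remains to bound the errors. The numbers $x_j(u)$ are nondecreasing in $j$. So, given the outcome of $\mathsf{Compress}$, the entries of $\chi_j$ are independent with means $x_j(u)$. Consequently, for each $j\in[k]$,
\[
\E\norm{x_j}^2\le\E\norm{x_j}_1\le\E|F|,\qquad\E\norm{P(\chi_j-x_j)}^2\le\E\norm{x_j}_1/\Delta\le\E|F|/\Delta.
\]
Combining these with Theorem~\ref{thm:compress} gives
\[
\E\sum_{j=1}^k\norm{z_j-P\chi_j}^2\le2k\big(\theta^{-10}+1/\Delta\big)\E|F|+2n^{-7}\le4\theta^{-9}\E|F|+2n^{-7}.
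\]
By the Cauchy--Schwarz inequality, $\sum_v\err(v)^2\le\eps^2\theta^3\sum_j\norm{z_j-P\chi_j}^2$. Hence $\E\sum_v\err(v)^2/\eps\le\eps\E|F|+\eps n^{-6}$. Summing~\eqref{eq:dev} over $F$ completes the proof.
\end{proof}

\subsection{The Full Protocol}

Make step $0$ as an exact step. Then run phases as long as $\Delta>\Delta^*:=\max\{(\ln n)^{360},\,b/\log n\}$. Since $\Delta^*\ge\sqrt b$, there are $O(R)$ phases. Let $t_0$ be the last step made so far. We finish in one of two ways.
\begin{itemize}
\item If $\Delta^*=(\ln n)^{360}$, make all remaining steps as exact steps. There are $O(\eps^{-1}\log\log n)$ of them. This is $O(R/\eps)$, because $b$ is polylogarithmic in this case.
\item Otherwise, each active vertex writes $\bar y(v)$ and the list of its active neighbors, using $O(b)$ bits. All remaining steps are then carried out without communication, using the public quantity $y_t(v)+\bar y(v)-y_{t_0}(v)\in[y_t(v),y_t(v)+\eps]$ in place of $y_t(v)$.
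\end{itemize}
In both cases, a vertex that freezes after the last phase has load in $[1-\eps,1+\eps]$, and a vertex that never freezes has load less than $1$. Let $C$ be the set of frozen vertices. It is a vertex cover, since two adjacent vertices outside $C$ would have loads at least $\omega_T\ge1$.

Give the edge $uv$ the weight $\phi_{uv}:=\omega_{\min(\tau_u,\tau_v)}$. The weights at $v$ sum to $\ell(v)$. Therefore
\[
\phi'_{uv}:=\frac{\phi_{uv}}{\max\{1,\ell(u),\ell(v)\}}
\]
is a fractional matching. Denote its total weight by $|\phi'|$.

\begin{claim}\label{clm:fractional}
$\E|\phi'|\ge\frac{1-7\eps}{2}\E|C|$.
\end{claim}
\begin{proof}
If $G$ has no edges, then no vertex freezes. Otherwise $|C|\ge1$. Summing Claim~\ref{clm:phase} over the phases and adding the vertices that freeze later gives $\E\sum_{v\in C}|\ell(v)-1|\le7\eps\E|C|$.

Charge the loss $\phi_{uv}-\phi'_{uv}$ to an endpoint of larger load. A vertex $v$ is charged at most $\max\{0,\ell(v)-1\}$ in total, and this is zero outside $C$. Thus
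\[
|\phi'|\ge\sum_{v\in C}\Big(\frac{\ell(v)}2-\max\{0,\ell(v)-1\}\Big)=\frac12\sum_{v\in C}\big(1-|\ell(v)-1|\big).
\]
Take expectations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Part~(1)]
Every fractional matching has weight at most $\vc(G)$. So Claim~\ref{clm:fractional} gives $\E|C|\le2\vc(G)/(1-7\eps)$. Rescale $\eps$ by a constant factor.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:primitive}]
Run the protocol with $\eps=1/49$ and add one round. Each vertex declares itself a proposer or a receiver by a fair coin. A proposer $v$ names at most one neighbor, choosing $u$ with probability $\phi_{uv}/\max\{1,\ell(v)\}$. Each receiver that is named is matched to the smallest proposer that names it. This defines a matching $M$.

Let $a_u:=\sum_v\phi'_{uv}\le1$. Each neighbor $v$ names $u$ independently, with probability at least $\phi'_{uv}/2$. So $u$ is a matched receiver with probability at least $\frac12(1-e^{-a_u/2})\ge a_u/6$. Hence $\E|M|\ge\E|\phi'|/3\ge\E|C|/7$.
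\end{proof}

\section{Upper Bounds for $(1+\eps)$-Approximate Matching}\label{sec:boost}

We now derive Parts~(2) and~(3) of Theorem~\ref{thm:main} from Lemma~\ref{lem:primitive}. The first step is a matching that becomes maximal once a few vertices are discarded.

\begin{lemma}\label{lem:almost}
For $\delta\in(0,1/2)$ and a graph $G'$, one can find in $O(R\log(1/\delta))$ rounds a matching $M'$ and a vertex set $X'$ such that $V(M')\cup X'$ is a vertex cover of $G'$ and $\E|X'|\le\delta\,\opt(G')$.
\end{lemma}
\begin{proof}
Repeatedly apply Lemma~\ref{lem:primitive} to the subgraph induced by the unmatched vertices. Let $M_i$ be the matching found in the $i$-th call, and let $\mu_i$ be the maximum matching size in the subgraph that remains after it. Then $\mu_i+|M_i|\le\mu_{i-1}$. Given the past, $\E|M_i|\ge\mu_{i-1}/7$, because a vertex cover is at least as large as any matching. Thus $\E\mu_j\le(6/7)^j\opt(G')$.

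Let $M':=M_1\cup\dots\cup M_j$, and let $X'$ be the cover returned by one more call. Then $\E|X'|\le7\E\mu_j$, so $j=O(\log(1/\delta))$ suffices.
\end{proof}

\subsection{Bipartite Graphs}

We adapt the auction of Assadi, Liu, and Tarjan~\cite{ALT21}. Call the two sides \emph{bidders} and \emph{items}, and let $L:=\lceil3/\eps\rceil$. The public state consists of a matching $M$, a set $X$ of discarded vertices, and a price $c(j)\in\{0,\dots,L\}$ for each item. Initially $M$ and $X$ are empty and all prices are zero. For a bidder $i$, let
\[
m(i):=\min\big(\{L\}\cup\{c(j):j\in N(i)\setminus X\}\big).
\]

\begin{framed}
\noindent\textbf{Protocol $\mathsf{Auction}$.} Repeat $3L^2$ times:
\begin{enumerate}
\item Each bidder writes $m(i)$. Let $G'$ consist of the edges $ij$ such that $i$ is unmatched, $i,j\notin X$, and $c(j)=m(i)<L$.
\item Apply Lemma~\ref{lem:almost} to $G'$ with $\delta:=1/(3L^3)$, obtaining $M'$ and $X'$.
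\item For each $ij\in M'$, take $j$ from its current owner if it has one, match it to $i$, and increase $c(j)$ by one. Add $X'$ to $X$.
\end{enumerate}
\end{framed}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Part~(2)]
The protocol takes $O(L^2\log L\cdot R)$ rounds. The prices, the values $m(i)$, and $|M|$ never decrease. An item is matched exactly when its price is positive. Every $ij\in M$ satisfies $c(j)\le m(i)+1$, since the price of $j$ does not change while $i$ holds it.

Fix a maximum matching $M^*$, and let $\mu:=|M^*|$. At the start of an iteration, call a bidder $i$ \emph{unhappy} if it is matched in $M^*$, unmatched in $M$, not in $X$, and has $m(i)<L$. Since $V(M')\cup X'$ covers $G'$, each unhappy bidder is matched in $M'$, or enters $X$, or sees $m(i)$ increase. Over the whole execution, the first outcome occurs at most $\sum_jc(j)\le L\mu$ times. The second occurs at most $\mu$ times and the third at most $L\mu$ times. So some iteration starts with at most $\mu/L$ unhappy bidders.

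Consider that moment. Put $a(i):=L-c(j)$ if $ij\in M$, and $a(i):=0$ if $i$ is unmatched. Let $ij\in M^*$ be an edge that avoids $X$ and whose bidder is not unhappy. If $i$ is matched, then $a(i)\ge L-m(i)-1\ge L-c(j)-1$. If $i$ is unmatched, then $c(j)=L$. In both cases $a(i)+c(j)\ge L-1$. Hence
\[
L|M|=\sum_ia(i)+\sum_jc(j)\ge(L-1)\big(\mu-\mu/L-|X|\big).
\]
It follows that $|M|\ge(1-2/L)\mu-|X|$, and this remains true until the end. At the end, $\E|X|\le3L^2\delta\mu=\mu/L$. Therefore $\E|M|\ge(1-3/L)\mu\ge(1-\eps)\mu$.
\end{proof}

\subsection{General Graphs}

We use the reduction of Lotker, Patt-Shamir, and Pettie~\cite{LPP15}.

\begin{proof}[Proof of Theorem~\ref{thm:main}, Part~(3)]
Let $L:=\lceil3/\eps\rceil$, $\beta:=2^{-(2L+1)}$, and $\mu:=\opt(G)$. Start with $M=\emptyset$ and repeat the following. Publicly color the vertices with two colors uniformly at random. Delete the endpoints of the monochromatic edges of $M$, and let $G'$ consist of the bichromatic edges among the remaining vertices. Apply Part~(2) to $G'$ with accuracy $\beta/L$, and replace $M\cap G'$ by its output. The result is again a matching.

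Let $\sigma:=\mu-|M|$ before an iteration, and let $\sigma'$ be its value afterwards. The symmetric difference of $M$ and a maximum matching contains $\sigma$ vertex-disjoint augmenting paths. At most $\mu/L$ of them contain more than $L$ edges of $M$. Each of the others has at most $2L+1$ edges, so it lies in $G'$ with probability at least $\beta$. Thus, given $M$,
\[
\E\big[\opt(G')-|M\cap G'|\big]\ge\beta(\sigma-\mu/L).
\]
The bipartite protocol loses at most $\beta\mu/L$ in expectation. Therefore
\[
\E[\sigma'\mid M]-2\mu/L\le(1-\beta)(\sigma-2\mu/L).
\]
After $\lceil\beta^{-1}\ln L\rceil$ iterations, $\E\sigma\le3\mu/L\le\eps\mu$. The total number of rounds is $2^{O(L)}\cdot R$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AGM12} K.~J. Ahn, S.~Guha, and A.~McGregor. Analyzing graph structure via linear measurements. In \emph{SODA}, 2012.

\bibitem{AP10} A.~B. Aleksandrov and V.~V. Peller. Operator H\"older--Zygmund functions. \emph{Advances in Mathematics}, 224, 2010.

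\bibitem{ANRW15} N.~Alon, N.~Nisan, R.~Raz, and O.~Weinstein. Welfare maximization with limited interaction. In \emph{FOCS}, 2015.

\bibitem{ABB19} S.~Assadi, M.~Bateni, A.~Bernstein, V.~Mirrokni, and C.~Stein. Coresets meet EDCS: Algorithms for matching and vertex cover on massive graphs. In \emph{SODA}, 2019.

\bibitem{ABK25} S.~Assadi, S.~Behnezhad, C.~Konrad, K.~K. Naidu, and J.~Sundaresan. Settling the pass complexity of approximate matchings in dynamic graph streams. In \emph{SODA}, 2025.

\bibitem{AKL17} S.~Assadi, S.~Khanna, and Y.~Li. On estimating maximum matching size in graph streams. In \emph{SODA}, 2017.

\bibitem{AKO20} S.~Assadi, G.~Kol, and R.~Oshman. Lower bounds for distributed sketching of maximal matchings and maximal independent sets. In \emph{PODC}, 2020.

\bibitem{AKZ22} S.~Assadi, G.~Kol, and Z.~Zhang. Rounds vs communication tradeoffs for maximal independent sets. In \emph{FOCS}, 2022. arXiv:2209.09049.

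\bibitem{ALT21} S.~Assadi, S.~C. Liu, and R.~E. Tarjan. An auction algorithm for bipartite matching in streaming and massively parallel computation models. In \emph{SOSA}, 2021.

\bibitem{BO17} M.~Braverman and R.~Oshman. A rounds vs.\ communication tradeoff for multi-party set disjointness. In \emph{FOCS}, 2017.

\bibitem{CCL15} D.~Cheng, Y.~Cheng, Y.~Liu, R.~Peng, and S.-H. Teng. Spectral sparsification of random-walk matrix polynomials. arXiv:1502.03496, 2015.

\bibitem{CLM18} A.~Czumaj, J.~\L\k{a}cki, A.~M\k{a}dry, S.~Mitrovi\'c, K.~Onak, and P.~Sankowski. Round compression for parallel matching algorithms. In \emph{STOC}, 2018.

\bibitem{DP26} P.~Davies-Peck. Distributed approximate maximum matching and minimum vertex cover via generalized graph decomposition. arXiv:2605.13264, 2026.

\bibitem{DNO14} S.~Dobzinski, N.~Nisan, and S.~Oren. Economic efficiency requires interaction. In \emph{STOC}, 2014.

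\bibitem{DKO14} A.~Drucker, F.~Kuhn, and R.~Oshman. On the power of the congested clique model. In \emph{PODC}, 2014.

\bibitem{GGK18} M.~Ghaffari, T.~Gouleakis, C.~Konrad, S.~Mitrovi\'c, and R.~Rubinfeld. Improved massively parallel computation algorithms for MIS, matching, and vertex cover. In \emph{PODC}, 2018.

\bibitem{GU19} M.~Ghaffari and J.~Uitto. Sparsifying distributed algorithms with ramifications in massively parallel computation and centralized local computation. In \emph{SODA}, 2019.

\bibitem{II86} A.~Israeli and A.~Itai. A fast and simple randomized parallel algorithm for maximal matching. \emph{Information Processing Letters}, 22, 1986.

\bibitem{KMW16} F.~Kuhn, T.~Moscibroda, and R.~Wattenhofer. Local computation: Lower and upper bounds. \emph{Journal of the ACM}, 63, 2016.

\bibitem{LMSV11} S.~Lattanzi, B.~Moseley, S.~Suri, and S.~Vassilvitskii. Filtering: A method for solving graph problems in MapReduce. In \emph{SPAA}, 2011.

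\bibitem{LPP15} Z.~Lotker, B.~Patt-Shamir, and S.~Pettie. Improved distributed approximate matching. \emph{Journal of the ACM}, 62, 2015.

\bibitem{RV07} M.~Rudelson and R.~Vershynin. Sampling from large matrices: An approach through geometric functional analysis. \emph{Journal of the ACM}, 54, 2007.

\bibitem{Tro12} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Foundations of Computational Mathematics}, 12, 2012.

\end{thebibliography}

\end{document}
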